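\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}

\theoremstyle{plain}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{setup}[theorem]{Set-up}

\newcommand{\QEDA}{\hfill\ensuremath{\blacksquare}\medskip}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\bw}{{\textstyle\bigwedge}}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[The threshold for property $N_p$ on a general curve]{The threshold for property $N_p$ on a general curve via degeneration to unions of elliptic curves and lines}
\author{Claude}
\date{Autonomous unpublished manuscript}

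\begin{abstract}
We determine asymptotically the least degree in which a general line bundle on a general curve of genus $g$ satisfies property $N_p$. For every fixed $p$ it is $g+\sqrt{(p+2)g}+O(g^{1/4})$. The best bound previously known to us for $p\geq 1$ is about $3g/2$. More precisely, let the degree be $g+r$. We show that $N_p$ holds if $g\leq r^2/(p+2)-260\,r^{3/2}$, and that $K_{p+1,1}$ vanishes if $g\geq r^2/(p+2)+40\,r^{3/2}$. Hence, outside $O(g^{1/4})$ values of the degree, any fixed number of columns of the Betti table is as small as the Hilbert function allows. The proofs specialize the curve to a union of many copies of an elliptic curve $E$ joined by lines. The main part of the Koszul complex is then governed by logarithmic vector fields on a power of $E$.
\end{abstract}

\maketitle

\section{Introduction}

\begin{definition}
Let $L$ be a line bundle on a smooth complex projective curve $C$ and let $V=H^0(L)$. The Koszul group $K_{p,q}(C,L)$ is the homology of
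$$\bw^{p+1}V\otimes H^0(L^{q-1})\to \bw^{p}V\otimes H^0(L^{q})\to \bw^{p-1}V\otimes H^0(L^{q+1}),$$
and $b_{p,q}$ denotes its dimension. An ample and globally generated $L$ satisfies \emph{property $N_p$} if $K_{j,q}(C,L)=0$ for all $j\leq p$ and $q\geq 2$.
\end{definition}

Thus $N_0$ says that $L$ gives a projectively normal embedding, $N_1$ adds that the ideal is generated by quadrics, and $N_p$ that the resolution of the ideal is linear for $p$ steps. Green \cite{Gre84} proved that $N_p$ holds whenever $\deg L\geq 2g+1+p$. A basic problem since then has been to find how far the degree can be lowered when $C$ and $L$ are general. The surveys \cite{AF11} and \cite{Far17} describe this circle of questions.

There is an obvious constraint. Let $L$ be nonspecial and globally generated of degree $d=g+r$, so that it maps $C$ to $\PP^r$. Riemann--Roch gives
\begin{equation}\label{euler}
b_{p+1,1}-b_{p,2}=\chi_p(g,r):=\binom{r-1}{p}\left(\frac{r(r-p-1)}{p+2}-g\right).
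\end{equation}
So $N_p$ fails if $g>r^2/(p+2)$. The maximal rank problem for syzygies asks whether, for general $(C,L)$, one of the two numbers on the left is zero. For $p=0$ the answer is yes, by Ballico and Ellia \cite{BE87}. In this article we show that the answer is yes for every $p$, as soon as $g$ is not too close to $r^2/(p+2)$. There are two vanishings to prove, and we outline them in turn. Put $h=p+2$.

\subsection{Vanishing of $K_{p,2}$ below the threshold}
Take about $\sqrt r$ elliptic normal curves $E_i$ of degree $n\approx\sqrt r$, all isomorphic to one curve $E$ and spanning independent subspaces. Join them by lines. The Koszul complex of the union is graded by multisets of $h$ indices $i$. The argument has three steps.
\begin{enumerate}
\item Suppose the $h$ indices are distinct. We move the endpoints of the lines onto graphs of translations of $E$. The graded piece is then computed by vector fields on $E^h$ tangent to a normal crossings divisor, and a vanishing theorem allows about $2n^2/h$ lines between any two components. This is asymptotically all that \eqref{euler} permits.
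\item Pieces with a repeated index are out of reach of this vanishing theorem. To treat them we make the $E_i$ pass through a common pool of points. The pool barely changes $r$, but it at least triples the degree of each component. The extra sections solve the problem for a repeated index, up to an error in pieces with more distinct indices.
\item We conclude by descending induction on the number of distinct indices, and smooth the curve.
\end{enumerate}

\subsection{Vanishing of $K_{p+1,1}$ above the threshold}
With slightly more lines, the same vector fields show that no syzygy has a component with $h$ distinct indices. Every other syzygy is then destroyed by projecting from about $h\sqrt r$ suitable points of the curve. We obtain the following.

\begin{theorem}[see Theorems \ref{below} and \ref{above}]\label{main}
Let $C$ be a general curve of genus $g$, let $L$ be a general line bundle of degree $g+r$ with $r\geq 2$, and let $p\geq 0$.
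\begin{enumerate}
\item If $g\leq \dfrac{r^2}{p+2}-260\,r^{3/2}$, then $L$ satisfies $N_p$.
\smallskip
\item If $g\geq \dfrac{r^2}{p+2}+40\,r^{3/2}$, then $K_{p+1,1}(C,L)=0$.
\end{enumerate}
\end{theorem}

\begin{corollary}[see Corollary \ref{betti}]
Fix $p\geq 0$ and let $g\to\infty$.
\begin{enumerate}
\item The least degree in which a general line bundle on a general curve of genus $g$ satisfies $N_p$ is
$$g+\sqrt{(p+2)g}+O(g^{1/4}).$$
\item For all but $O(g^{1/4})$ values of $r\geq 2$, a general pair has $b_{j+1,1}=\max(\chi_j,0)$ and $b_{j,2}=\max(-\chi_j,0)$ for all $j\leq p$.
\end{enumerate}
\end{corollary}

Let us compare with earlier work. For $p=0$ the exact answer is known, also for special series \cite{JP16,Lar17}. For $p\geq 1$ the best result we know is the generic case of the secant conjecture of Green and Lazarsfeld \cite{GL86}, proved by Farkas and Kemeny \cite{FK16}. It applies when $d\geq 2g+p+1-\lfloor (g-1)/2\rfloor$, that is, when $r$ is at least about $g/2$. Theorem \ref{main} lowers this to the order $\sqrt g$, with the optimal constant. Betti numbers of general curves in large degree are studied in \cite{LLP26}. For special series with Brill--Noether number zero, the analogous question underlies the Koszul divisors of \cite{Far09}.

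We do not decide what happens between the two bounds of Theorem \ref{main}, and part (1) is empty once $p$ is of the order of $\sqrt r$. In particular we say nothing about the Prym--Green conjecture \cite{CEFS13}, where $p\approx r/2$; see \cite{PW26,Tru26} for its present state in even genus. The constants $260$ and $40$ are not optimized.

Several of our tools are classical. Attaching secant lines is the basic move of \cite{BE87}. The reading of syzygies as sections on products goes back to Green \cite{Gre84b}, and the filtrations of kernel bundles are those of \cite{Laz89}. The pool of points is arranged as a cover-free family in the sense of \cite{KS64,EFF85}.

\section{Main tools on syzygies of reducible curves}\label{tools}

\noindent\textbf{Notation.}
\begin{enumerate}
\item[(a)] For a globally generated line bundle $L$ on a projective curve $X$ we write $V=H^0(L)$ and $M=M_L=\ker(V\otimes\OO_X\to L)$.
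\item[(b)] For $x\in X$ we trivialize the fibre $L_x$ and regard $x$ as an element of $V^*$. Contraction with $x$ on $\bw V$ is written $\iota_x$.
\item[(c)] A pair $(X,L)$ is \emph{admissible of type $(g,r)$} if $X$ is a connected reduced projective curve of arithmetic genus $g$, each singularity of $X$ is analytically the union of the coordinate axes in an affine space, and $L$ is globally generated with $h^0(L)=r+1$ and $h^1(L)=0$.
\end{enumerate}

Let $(C,L)$ be smooth and admissible. The sequences $0\to\bw^{j+1}M\to\bw^{j+1}V\otimes\OO\to\bw^jM\otimes L\to0$ give $K_{j,q}=0$ for $q\geq 3$ and $K_{j,2}=H^1(\bw^{j+1}M\otimes L)$; see \cite{Laz89}. So $N_{h-2}$ is equivalent to
\begin{equation}\label{van}
H^1(\bw^{k-1}M\otimes L)=0\qquad\text{for }2\leq k\leq h .
\end{equation}

\begin{lemma}\label{smooth}
Let $(X,L)$ be admissible of type $(g,r)$.
\begin{enumerate}
\item The pair is the special fibre of a flat family of admissible pairs with smooth general fibre. Finitely many given smooth points of $X$ can be extended to sections.
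\item If $(X,L)$ satisfies \eqref{van}, then a general smooth pair of type $(g,r')$ satisfies $N_{h-2}$ for every $r'\geq r$.
\end{enumerate}
\end{lemma}

\noindent\textit{Proof.}
The union of the axes in $\mathbb A^m$ is a hyperplane section of the affine cone over the rational normal curve of degree $m$. Moving the hyperplane off the vertex smooths it. A reduced projective curve with smoothable singularities is smoothable \cite[\S 29]{Har10}. After an \'etale base change, smooth points extend to sections. Since $L$ has a divisor supported in the smooth locus, it extends as well. Admissibility is an open condition, so (1) follows.

Condition \eqref{van} is also open, and smooth pairs of given genus and degree form an irreducible family. This gives (2) for $r'=r$. To pass from a smooth pair $(C,L)$ to $(C,L(x))$, use $0\to M_L\to M_{L(x)}\to\OO(-x)\to 0$. It yields
$$0\to\bw^{k-1}M_L\otimes L(x)\to\bw^{k-1}M_{L(x)}\otimes L(x)\to\bw^{k-2}M_L\otimes L\to0,$$
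and both ends have no $H^1$. \QEDA

Next we record the effect of adding lines. Let $Y$ be a reduced projective curve, possibly disconnected, with a globally generated $L$ such that $H^1(L)=0$. A \emph{chord} is a pair $c=(x,y)$ of smooth points that are linearly independent in $V^*$. We write $V_c\subset V$ for the sections vanishing at both. To \emph{attach} $c$ means to glue a copy $\ell_c$ of $\PP^1$ to $Y$ at $x$ and $y$, and to extend $L$ by $\OO(1)$. This raises the arithmetic genus by one, does not change $V$, and keeps $L$ globally generated with $H^1(L)=0$.

\begin{lemma}\label{chords}
Let $X$ be obtained from $Y$ by attaching pairwise disjoint chords, and let $F=\bw^{k-1}M\otimes L$ with $k\geq 2$. Suppose that $H^1(Y,F)=0$ and that the map
$$\Phi\colon H^0(Y,F)\to\bigoplus_c\bw^{k-2}V_c,\qquad \Phi_{(x,y)}(\gamma)=\iota_y\gamma(x)+\iota_x\gamma(y),$$
is surjective. Then $H^1(X,F)=0$.
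\end{lemma}

\noindent\textit{Proof.}
Write $V=V_c\oplus\langle\xi,\eta\rangle$ with $\xi,\eta$ dual to $x,y$. At the point $\alpha x+\beta y$ of $\ell_c$, the fibre of $M$ is spanned by $V_c$ and $\beta\xi-\alpha\eta$. Therefore
$$F|_{\ell_c}=\bigl(\bw^{k-1}V_c\otimes\OO(1)\bigr)\oplus\bigl((\beta\xi-\alpha\eta)\wedge\bw^{k-2}V_c\otimes\OO\bigr).$$
So $H^1(\ell_c,F)=0$, and $(u,v)\mapsto\iota_yu+\iota_xv$ identifies the cokernel of $H^0(\ell_c,F)\to F_x\oplus F_y$ with $\bw^{k-2}V_c$. The Mayer--Vietoris sequence finishes the proof. \QEDA

From now on $E$ is a fixed elliptic curve.

\begin{lemma}\label{kernel}
Let $N$ and $P$ be line bundles on $E$ with $\deg N\geq 2$ and $\deg P\geq a+2$. Then $H^1(\bw^aM_N\otimes P)=0$.
\end{lemma}

\noindent\textit{Proof.}
Remove points from $N$ until its degree is $2$. This filters $M_N$ by line bundles, one of degree $-2$ and the others of degree $-1$. Hence $\bw^aM_N\otimes P$ is filtered by line bundles of positive degree. \QEDA

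The following theorem is the source of the constant $1/(p+2)$ on both sides of the threshold.

\begin{theorem}\label{log}
Let $N_1,\dots,N_k$ be line bundles of degree $n$ on $E$, where $k\geq 2$, and let $\NN=N_1\boxtimes\dots\boxtimes N_k$ on $A=E^k$. Let $J_1,\dots,J_k\subset E$ be sets of at most $j$ points. For each $i<l$ choose $s$ general points $\tau_{il}^1,\dots,\tau_{il}^s\in E$ and put $D_{il}^\nu=\{z_i-z_l=\tau_{il}^\nu\}\subset A$.
\begin{enumerate}
\item Suppose $n>sk+j$. Given arbitrary $\psi_{il}^\nu\in H^0(D_{il}^\nu,\NN)$, there are $b_1,\dots,b_k\in H^0(\NN)$ such that $b_i-b_l=\psi_{il}^\nu$ on $D_{il}^\nu$ and $b_i=0$ on $\{z_i\in J_i\}$.
\item Suppose $n<sk$. If $b_1,\dots,b_k\in H^0(\NN)$ satisfy $b_i=b_l$ on every $D_{il}^\nu$, then $b_1=\dots=b_k$.
\end{enumerate}
\end{theorem}

\noindent\textit{Proof.}
(1) Let $D$ be the sum of all $D_{il}^\nu$ and all $\{z_i=a\}$ with $a\in J_i$. View these components as edges $il$ and $0i$ of a multigraph on $\{0,\dots,k\}$. The components forming a cycle have a common point only if a signed sum of their constants is zero. This does not happen, because the $\tau_{il}^\nu$ are general. So the components through any point form a forest, and their differentials are independent. Thus $D$ has simple normal crossings, and every nonempty intersection $D_S$ of a set $S$ of components is a translate of an abelian subvariety.

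Regard $(b_1,\dots,b_k)$ as a section of $T_A\otimes\NN$. The components $D_e$ have trivial normal bundles, and in the sequence
$$0\to T_A(-\log D)\otimes\NN\to T_A\otimes\NN\to\bigoplus_e\NN|_{D_e}\to0$$
the last map is given by $b_i-b_l$ or by $b_i$. It suffices to show that the first term has no $H^1$. As $K_A$ is trivial, this term is $\Omega^{k-1}_A(\log D)\otimes\NN(-D)$. By the weight filtration \cite[3.1.5]{Del71}, it is an iterated extension of the sheaves $\Omega_{D_S}^{k-1-|S|}\otimes\NN(-D)$, and each of these is a sum of copies of $\NN(-D)|_{D_S}$.

Up to a positive factor, the Hermitian form of $\NN(-D)$ is
$$\sum_i(n-|J_i|)\,|z_i|^2-s\sum_{i<l}|z_i-z_l|^2=\sum_i(n-|J_i|-sk)\,|z_i|^2+s\Bigl|\sum_iz_i\Bigr|^2 .$$
It is positive definite. So $\NN(-D)$ is ample and has no higher cohomology on any $D_S$ \cite[\S16]{Mum70}.

(2) Now let $D$ be the sum of the $D_{il}^\nu$ alone, and let $\pi\colon A\to A'$ be the quotient by the small diagonal. Then $D=\pi^*D'$ for a simple normal crossings divisor $D'$. Modulo tuples with equal entries, $(b_i)$ is a section of
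$$\pi^*T_{A'}(-\log D')\otimes\NN\cong\pi^*\Omega_{A'}^{k-2}(\log D')\otimes\NN(-D).$$
This sheaf is an iterated extension of copies of $\NN(-D)|_{D_S}$ with $|S|\leq k-2$. Such a $D_S$ has dimension at least two, so it has a nonzero tangent vector with $\sum z_i=0$. On that vector the Hermitian form equals $(n-sk)\sum|z_i|^2<0$. Hence $\NN(-D)|_{D_S}$ has no sections. \QEDA

\section{Unions of elliptic curves through a common pool of points}\label{construction}

In this section we construct the curves that prove Theorem \ref{main}(1).

\begin{proposition}\label{existence}
Let $h\geq2$ and $n\geq 50h$ be integers, and let $g$ be an integer with
$$25n^2\leq g\leq\frac{n^4}{h}-3n^3 .$$
Then there is an admissible pair of type $(g,r)$ with $r<(n+6h)^2$ that satisfies \eqref{van}.
\end{proposition}

We need two lemmas. The first says which points of the pool lie on which components.

\begin{lemma}\label{pool}
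There is a set $\Gamma=A_1\cup\dots\cup A_n$ with $|\Gamma|\leq 12hn$ and $|A_i|\leq 24n$, such that each $A_i$ has at least $2n$ elements outside the union of any $h-2$ of the others.
\end{lemma}

\noindent\textit{Proof.}
Take $12hn$ points and put each in each $A_i$ independently with probability $1/h$. Discard the points that are not used. The mean of $|A_i|$ is $12n$, so by Chernoff's bound $|A_i|>24n$ has probability at most $e^{-4n}$.

The number of elements of $A_i$ outside $h-2$ given other sets has mean $12n(1-1/h)^{h-2}>4n$. So it is less than $2n$ with probability at most $e^{-n/2}$. Since $n\geq 50h$, there are at most $n(en/h)^h\leq ne^{n/10}$ such events. Finally $ne^{-4n}+ne^{-2n/5}<1$. \QEDA

\begin{setup}\label{setup}
Let $E_1,\dots,E_n$ be copies of $E$. Identify each $A_i$ with a set of distinct points of $E_i$. Let $Y$ be obtained by gluing, for each $a\in\Gamma$, all the points labelled $a$, with independent tangent directions. For $J\subset\Gamma$ we also write $J$ for the divisor $J\cap A_i$ on $E_i$.

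Choose line bundles $N_i$ of degree $n$ on $E_i$, put $L_i=N_i(A_i)$, and glue the $L_i$ to a line bundle $L$ on $Y$. Put $V_i=H^0(N_i)$ and $V^0=\bigoplus V_i$. Then $L$ is globally generated, $H^1(L)=0$, and evaluation on $\Gamma$ gives
$$0\to V^0\to V\to\CC^\Gamma\to0 .$$
On $E_i$ put
$$M_i^0=\ker(V^0\otimes\OO\to N_i)=M_{N_i}\oplus\bigoplus_{l\neq i}V_l\otimes\OO .$$
All chords in this section have $x\in E_i\setminus A_i$ and $y\in E_l\setminus A_l$ with $i\neq l$. We put $V_c^0=V_c\cap V^0$.

For $J\subset\Gamma$ and $q\geq 2$, let $Z_{J,q}$ be the space of families
$$\gamma=(\gamma_i),\qquad\gamma_i\in H^0\bigl(E_i,\bw^{q-1}M_i^0\otimes L_i(-2J)\bigr),$$
such that for each $a\in\Gamma\setminus J$ the value $\gamma_i(a)\in\bw^{q-1}V^0$ is the same for all $E_i$ through $a$. The formula of Lemma \ref{chords} defines
$$\Phi_{J,q}\colon Z_{J,q}\to\bigoplus_c\bw^{q-2}V^0_c .$$
\end{setup}

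The second lemma replaces $V$ by the multigraded space $V^0$.

\begin{lemma}\label{reduction}
Let $2\leq k\leq h$ and $F=\bw^{k-1}M\otimes L$. Then $H^1(Y,F)=0$. If $\Phi_{J,q}$ is surjective whenever $q\geq 2$ and $q+|J|=k$, then the map $\Phi$ of Lemma \ref{chords} is surjective.
\end{lemma}

\noindent\textit{Proof.}
The snake lemma gives an exact sequence of bundles on $E_i$,
\begin{equation}\label{snake}
0\to M_i^0\to M|_{E_i}\to\bigoplus_{a\in\Gamma}\OO_{E_i}(-a)\to0,
\end{equation}
where $\OO_{E_i}(-a)=\OO_{E_i}$ if $a\notin A_i$. So $F|_{E_i}$ has an increasing filtration by subbundles $F_i^j$ with
\begin{equation}\label{graded}
F_i^j/F_i^{j-1}=\bigoplus_{|J|=j}\bw^{k-1-j}M_i^0\otimes L_i(-J).
\end{equation}
Since $n\geq k+1$, Lemma \ref{kernel} shows that these quotients have no $H^1$ after twisting by $-A_i$. Therefore
\begin{equation}\label{h1}
H^1(E_i,F_i^j(-A_i))=0\qquad\text{for all }i,j.
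\end{equation}
The sequence $0\to\bigoplus_i F|_{E_i}(-A_i)\to F\to F|_\Gamma\to0$ now gives $H^1(Y,F)=0$.

Next let $|J|=j$ and $\gamma\in Z_{J,k-j}$. We claim that there is $\widetilde\gamma\in H^0(Y,F)$ whose restriction to each $E_i$ lies in $F_i^j$, and maps in \eqref{graded} to $\gamma_i$ placed in the summand $J$.

We first choose its values $v_a\in F_a$ at the points $a\in\Gamma$. For $a\in J$ take $v_a=0$. This is compatible with every $\gamma_i$, because $\gamma_i$ vanishes at $a$ as a section of $\bw^{k-1-j}M_i^0\otimes L_i(-J)$.

Let $a\notin J$. For each $b\in J$ choose $\xi_b\in V$ that equals $1$ at $b$, vanishes on the rest of $\Gamma$, and vanishes doubly at $a$ on every branch. The last condition is reached by adding an element of $V^0$, as the $N_i$ are globally generated. Take $v_a=\gamma(a)\wedge\bigwedge_{b\in J}\xi_b$. On every branch through $a$, the map \eqref{snake} sends $\xi_b\in M_a$ to the standard generator of the summand $b$. Indeed, its component in the summand $a$ is, up to sign, the derivative of $\xi_b$ along that branch, which is zero. So $v_a$ lies in $F_i^j$ and lifts $\gamma_i(a)$, for every $E_i$ through $a$.

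By \eqref{h1} for $j-1$, each $\gamma_i$ lifts to a section of $F_i^j$ with the values $v_a$ on $A_i$. These sections glue, which proves the claim.

Finally, $V^0$ separates the two ends of any chord $c$, so $0\to V_c^0\to V_c\to\CC^\Gamma\to0$ is exact. This filters $\bw^{k-2}V_c$ with quotients $\bigoplus_{|J|=j}\bw^{k-2-j}V_c^0$. Both this filtration and the filtrations of the fibres $F_x,F_y$ are induced by the filtration of $\bw V$ by the number of factors outside $V^0$. Contraction preserves the latter, and on the graded pieces it acts only on the factors in $V^0$. So $\Phi(\widetilde\gamma)$ lies in the $j$-th step, and its class in the $j$-th quotient is $\Phi_{J,k-j}(\gamma)$, in the summand $J$. Surjectivity follows by induction on $j$. \QEDA

\noindent\textit{Proof of Proposition \ref{existence}.}
Put $s=\lceil n/h\rceil-2$, so that $h(s+1)<n$. For every $i<l$ take $s(2n-1)$ general chords joining $E_i$ to $E_l$. Fix $J$ and $q\geq2$ with $q+|J|\leq h$. We prove that $\Phi_{J,q}$ is surjective.

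\smallskip
\noindent\textbf{Decomposition of the target.}
Let $c=(x,y)$ join $E_i$ to $E_l$. The space $V_c^0$ is the direct sum of $H^0(N_i(-x))$, $H^0(N_l(-y))$ and the remaining $V_m$. So $\bw^{q-2}V_c^0$ is graded by $\mathbb N^n$. We say that its piece of multidegree $T$ has \emph{type} $B=T+e_i+e_l$. Thus $|B|=q$, and both $i$ and $l$ lie in $\supp B$.

Let $W_B$ be the sum, over all chords, of the pieces of type $B$. Call $i$ \emph{simple} if $B_i=1$ and \emph{repeated} if $B_i\geq2$. For a repeated $i$, let $W_{B,i}\subset W_B$ be the summand given by chords with an end on $E_i$. Let $W_B'\subset W_B$ be the summand given by chords joining two simple indices. Then $W_B=W_B'\oplus\sum_iW_{B,i}$. We establish two statements.
\begin{enumerate}
\item[(a)] Every element of $W_B'$ is in the image of $\Phi_{J,q}$ modulo $\sum_iW_{B,i}$.
\item[(b)] For $i$ repeated, every element of $W_{B,i}$ is in the image modulo the sum of the $W_{B'}$ with $|\supp B'|>|\supp B|$.
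\end{enumerate}
Together they give surjectivity, by descending induction on $|\supp B|$.

Each statement will follow from the surjectivity of a linear map depending algebraically on the chords. This is an open condition on an irreducible parameter space, and there are finitely many such conditions. So we may check each one at its own special position of the chords.

\smallskip
\noindent\textbf{Proof of (a).}
Let $I$ be the set of simple indices. We may assume $|I|\geq 2$. Put
$$R=\bigotimes_{m\text{ repeated}}\bw^{B_m}V_m,\qquad H=\bigotimes_{i\in I}V_i=H^0\bigl(E^I,\boxtimes_{i\in I}N_i\bigr),$$
and regard both as subspaces of $\bw V^0$. Take $w\in R$ and elements $b_i\in H$, for $i\in I$, such that $b_i$ vanishes on $\{z_i\in J\cap A_i\}$. Define
$$\gamma_i(z)=(\iota_zb_i)\wedge w\quad(i\in I),\qquad\gamma_m=0\quad(m\notin I).$$
These sections vanish on $\Gamma$, and doubly on $J$, so $\gamma\in Z_{J,q}$. The image of $\gamma$ lies in $W_B$. On a chord $(x,y)$ joining $i,l\in I$ it equals $\iota_y\iota_x(b_i-b_l)\wedge w$. So it is enough to show that the restrictions of $b_i-b_l$ to the subvarieties $\{z_i=x,\ z_l=y\}$ can be prescribed arbitrarily, for all these chords at once.

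For each $i<l$ in $I$, put $2n-1$ distinct chords on each of $s$ general graphs $\{x-y=\tau_{il}^\nu\}\subset E_i\times E_l$. The bundle $N_i\boxtimes N_l$ has degree $2n$ on such a graph, so these points impose independent conditions. Hence any prescribed restrictions extend to sections $\psi_{il}^\nu$ on the divisors $D_{il}^\nu\subset E^I$. Since $n>s|I|+|J|$, Theorem \ref{log}(1) provides the $b_i$.

\smallskip
\noindent\textbf{Proof of (b).}
Let $S=\supp B\setminus\{i\}$, so that $|S|\leq h-2$. Let $A'$ be the set of points of $A_i$ that lie neither in $J$ nor in any $A_l$ with $l\in S$. By Lemma \ref{pool}, $|A'|\geq 2n-h$. Thus the subsheaf $P=N_i(A'-J)$ of $L_i(-2J)$ has degree at least $3n-2h$. Take any
$$\gamma_i\in G:=H^0\bigl(E_i,\bw^{B_i-1}M_{N_i}\otimes P\bigr)\otimes\bigotimes_{l\in S}\bw^{B_l}V_l .$$
Its values lie in the piece $\Lambda\subset\bw^{q-1}V^0$ of multidegree $B-e_i$, and it vanishes on $A_i\setminus A'$.

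We extend $\gamma_i$ to an element $\gamma\in Z_{J,q}$. For $l\in S$ put $\gamma_l=0$. For $m\notin\supp B$, the trivial bundle $\Lambda\otimes\OO$ is contained in $\bw^{q-1}M_m^0$. Choose $\gamma_m\in\Lambda\otimes H^0(L_m(-2J))$ that agrees with $\gamma_i$ on $A_m\cap A'$ and vanishes on the rest of $A_m$. This is possible because $H^1(N_m(-J))=0$.

The contribution of $\gamma_m$ to $\Phi_{J,q}(\gamma)$ has type $B-e_i+e_m$. Since $i$ is repeated, this type has larger support than $B$. The contribution of $\gamma_i$ is its image under
\begin{equation}\label{star}
G\to W_{B,i},\qquad\gamma_i\mapsto\bigl(\iota_y\gamma_i(x)\bigr)_{(x,y)},
\end{equation}
where $(x,y)$ runs over the chords from $E_i$ to the $E_l$ with $l\in S$. It remains to show that \eqref{star} is surjective.

The map \eqref{star} is defined, with a target of constant dimension, also when some of the points $y$ coincide. On each $E_l$ with $l\in S$ choose $n$ points outside $A_l$ that form a basis of $V_l^*$. Move the ends $y$ to these points, with at most $2s$ ends at each, and keep the ends $x$ distinct. Write $\gamma_i=\sum_\sigma\gamma_\sigma\otimes e_\sigma$, where $e_\sigma$ is the monomial in the dual bases indexed by a set $\sigma$ of the chosen points.

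We have $\iota_ye_\sigma=\pm e_{\sigma\setminus y}$ if $y\in\sigma$, and $\iota_ye_\sigma=0$ otherwise. So \eqref{star} is a direct sum over $\sigma$. The summand for $\sigma$ evaluates $\gamma_\sigma$ at the ends $x$ of the chords with $y\in\sigma$. These form a reduced divisor $D_\sigma$ of degree at most $2sh<2n-2h$. Hence $\deg P(-D_\sigma)\geq n\geq B_i+1$, and the evaluation is surjective by Lemma \ref{kernel}.

\smallskip
\noindent\textbf{Conclusion.}
By Lemmas \ref{reduction} and \ref{chords}, condition \eqref{van} holds after attaching all the chords, or any subset of them. Keep $n-1$ chords that connect the $E_i$. With $\mu$ chords in all, we obtain an admissible pair with
$$g=1+\sum_i|A_i|-|\Gamma|+\mu,\qquad r+1=n^2+|\Gamma|\leq(n+6h)^2 .$$
For $\mu=n-1$ the genus is at most $25n^2$. With all the chords it is at least
$$\binom n2(2n-1)s\geq\Bigl(n^3-\frac32n^2\Bigr)\Bigl(\frac nh-2\Bigr)\geq\frac{n^4}h-3n^3 .$$
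Every intermediate value occurs. \QEDA

\section{Applications to the Betti numbers of general curves}

\subsection{Property $N_p$ below the threshold}

\begin{theorem}\label{below}
If $g\leq r^2/(p+2)-260\,r^{3/2}$ and $r\geq 2$, then a general line bundle of degree $g+r$ on a general curve of genus $g$ satisfies $N_p$.
\end{theorem}

\noindent\textit{Proof.}
Put $h=p+2$. Since $g\geq0$, we have $\sqrt r\geq260h$. If $g\leq r-h$, the degree is at least $2g+p+2$ and Green's theorem \cite[Theorem 4.a.1]{Gre84} applies. So assume $g>r-h\geq 25(50h)^2$.

Let $n_1=\lfloor\sqrt r\rfloor-6h$. Then $\sqrt r-7h\leq n_1\leq\sqrt r$, so
$$\frac{n_1^4}h-3n_1^3\geq\frac{r^2}h-31\,r^{3/2}\geq g .$$
For $n\geq50h$ we have $n^4/h-3n^3\geq 47n^3\geq25(n+1)^2$, so consecutive intervals in Proposition \ref{existence} overlap. Hence $g$ lies in one of them with $50h\leq n\leq n_1$. The proposition gives an admissible pair of type $(g,r_0)$ satisfying \eqref{van}, with $r_0<(n+6h)^2\leq r$. Now apply Lemma \ref{smooth}(2). \QEDA

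\subsection{Linear syzygies above the threshold}

\begin{theorem}\label{above}
If $g\geq r^2/(p+2)+40\,r^{3/2}$ and $r\geq2$, then $K_{p+1,1}(C,L)=0$ for a general line bundle $L$ of degree $g+r$ on a general curve $C$ of genus $g$.
\end{theorem}

We use the following description of linear syzygies. Let $h\geq2$. To $\gamma\in\bw^{h-1}V\otimes V$ associate the multilinear form on $V^*$ given by
$$Q_\gamma(u_1,\dots,u_h)=\gamma(u_1)(u_2,u_3,\dots,u_h)+\gamma(u_2)(u_1,u_3,\dots,u_h),$$
where $\gamma(u)\in\bw^{h-1}V$ is the contraction of the last factor. We have $Q_\gamma=0$ exactly when $\gamma$ comes from $\bw^hV$. Call $Q_\gamma$ a \emph{syzygy form} of $(X,L)$ if $Q_\gamma(x,x,\cdot)=0$ for all $x\in X$. This says that $\gamma$ is a Koszul cycle. So the syzygy forms are the elements of $K_{h-1,1}(X,L)$.

Two consequences will be used. First, $K_{h-1,1}(L(-D))$ injects into $K_{h-1,1}(L)$ for an effective divisor $D$. Second, fixing the last argument of a syzygy form gives a syzygy form for $h-1$ when $h\geq3$. Thus $K_{j,1}=0$ implies $K_{j+1,1}=0$ for $j\geq1$.

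\medskip
\noindent\textit{Proof of Theorem \ref{above}.}
Put $n=\lceil\sqrt r\rceil$. We show that $K_{h-1,1}=0$ whenever
\begin{equation}\label{range}
2\leq h\leq n\qquad\text{and}\qquad g\geq r^2/h+13n^3 .
\end{equation}
This suffices. Indeed $n^2\leq2r$, so $14n^3\leq40r^{3/2}$. If $p+2\leq n$ we take $h=p+2$. Otherwise we take $h=n$, for which $r^2/h\leq n^3$, and use the second consequence above.

\smallskip
\noindent\textbf{The curve.}
Put $t=\lceil(r+1)/n\rceil+h-1$ and $s=\lfloor n/h\rfloor+1$. Then $h\leq t\leq2n$, $tn\leq r+hn$ and $sh>n$. Start with the disjoint union of $t$ copies $E_i$ of $E$, carrying line bundles $N_i$ of degree $n$. Thus $V=\bigoplus V_i$ with $V_i=H^0(N_i)$. Attach lines as follows.
\begin{enumerate}
\item For each $i<l$, attach $2n+1$ general chords on each of $s$ general graphs $\{x-y=\tau_{il}^\nu\}$.
\item Choose general points $x_i\in E_i$. Join $x_1$ to $x_2$ by a line, join a general point of that line to $x_3$, and continue up to $x_t$. Mark a general point $v$ of the last line. Do this $(h-1)n$ times independently.
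\end{enumerate}
The resulting nodal curve is connected, and its genus is
$$1+\binom t2s(2n+1)+(h-1)n(t-1)\leq\frac{(tn)^2}h+2t^2n+hnt\leq\frac{r^2}h+13n^3 .$$
Attach further chords until the genus is $g$, and call the resulting admissible pair $(X,L)$.

The marked points are general elements of the cone $\{\sum\lambda_ix_i\}\subset V^*$, which is irreducible and spans $V^*$. So they are linearly independent. For the same reason, their projections span $\bigoplus_{i\in T}V_i^*$ for every set $T$ of at most $h-1$ indices.

\smallskip
\noindent\textbf{Claim.} \emph{Let $Q=Q_\gamma$ be a syzygy form of $(X,L)$ that vanishes whenever one of its arguments is a marked point. Then $Q=0$.}

Decompose $\gamma$ and $Q$ by multidegree in $\mathbb N^t$. Consider first a multidegree consisting of a set $I$ of $h$ distinct indices. The corresponding component of $\gamma$ is a tuple $(b_i)_{i\in I}$ with $b_i\in\bigotimes_{l\in I}V_l\subset\bw^hV$. It takes $u\in V_i^*$ to $\iota_ub_i$.

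Let $(x,y)$ be a chord from step (1) joining $i,l\in I$. As $Q(z,z,\cdot)=0$ for all $z$ on its line, $Q(x,y,\cdot)=0$. Taking the piece of multidegree $I\setminus\{i,l\}$ gives $\iota_y\iota_x(b_i-b_l)=0$. Each graph carries $2n+1$ chords, while $N_i\boxtimes N_l$ has degree $2n$ on it. So $b_i=b_l$ on every $D_{il}^\nu$. By Theorem \ref{log}(2) all the $b_i$ are equal. Hence this component of $Q$ is zero.

Suppose $Q\neq0$. Choose arguments $u_1,\dots,u_h$, each lying in one of the $V_i^*$, with $Q(u_1,\dots,u_h)\neq0$ and with the set $T$ of indices that occur as large as possible. By the previous paragraph $|T|\leq h-1$, so some $u_a$ shares its index with another argument. Let $f$ be the linear form on $V^*$ obtained by varying $u_a$ alone. By the maximality of $T$, it vanishes on $V_m^*$ for all $m\notin T$. It also vanishes at the marked points, whose projections span $\bigoplus_{i\in T}V_i^*$. So $f=0$, a contradiction. This proves the claim.

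\smallskip
\noindent\textbf{Smoothing and projecting.}
Smooth $(X,L)$ together with its marked points by Lemma \ref{smooth}(1). Let $(C,L_C,D)$ be a general fibre, where $D$ is the sum of the marked points. Since $L$ and $L^2$ are nonspecial, the forms considered in the claim are the kernel of a map of vector bundles on the base. So the claim also holds on $C$, and this gives $K_{h-1,1}(C,L_C(-D))=0$.

The marked points are independent, so $L_C(-D)$ is nonspecial with $tn-(h-1)n\geq r+1$ sections. Subtracting general points, we reach a nonspecial bundle with $r+1$ sections and $K_{h-1,1}=0$. This vanishing is open among nonspecial pairs, which proves the assertion under \eqref{range}. \QEDA

\subsection{The Betti table and the length of the linear part}

\begin{corollary}\label{betti}
Let $C$ be a general curve of genus $g\geq 1$ and $L$ a general line bundle of degree $d=g+r$.
\begin{enumerate}
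\item For fixed $p$, the least $d$ for which $L$ satisfies $N_p$ is $g+\sqrt{(p+2)g}+O(g^{1/4})$.
\item For fixed $p$, and for all but $O(g^{1/4})$ values of $r\geq2$, we have
$$b_{j+1,1}=\max(\chi_j(g,r),0),\qquad b_{j,2}=\max(-\chi_j(g,r),0)\qquad(0\leq j\leq p).$$
\item Let $r\geq 2$ and $p_0=\lfloor r(r+1)/d\rfloor-2$. If $p_0\geq1$ and $g\geq17\,r^{7/4}$, then the largest $p$ for which $L$ satisfies $N_p$ is $p_0$ or $p_0-1$.
\end{enumerate}
The implied constants depend only on $p$.
\end{corollary}

\noindent\textit{Proof.}
A general line bundle that has sections is nonspecial. By \eqref{euler}, property $N_{r-1}$ fails for $g\geq1$, and for smaller $p$ property $N_p$ forces $r^2\geq(p+2)g$.

Neither part of Theorem \ref{main} applies to an index $j$ only if $|g-r^2/(j+2)|<260r^{3/2}$. For fixed $j$ this confines $r$ to an interval of length $O(g^{1/4})$ around $\sqrt{(j+2)g}$. Together with \eqref{euler}, this proves (1) and (2).

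For (3) put $h_0=p_0+2$. The second factor in \eqref{euler} is negative exactly when $(p+2)d>r(r+1)$. So $N_{p_0+1}$ fails. On the other hand, $h_0d\leq r(r+1)$ gives $g\leq r^2/h_0$, and hence $h_0\leq r^{1/4}/17$. Therefore
$$\frac{r^2}{h_0-1}-g\geq\frac{r^2}{h_0^2}\geq289\,r^{3/2},$$
and $N_{p_0-1}$ holds by Theorem \ref{below}. \QEDA

\begin{thebibliography}{CEFS13}

\bibitem[AF11]{AF11} M. Aprodu and G. Farkas, \emph{Koszul cohomology and applications to moduli}, arXiv:0811.3117.

\bibitem[BE87]{BE87} E. Ballico and Ph. Ellia, \emph{The maximal rank conjecture for nonspecial curves in $\PP^n$}, Math. Z. 196 (1987), 355--367.

\bibitem[CEFS13]{CEFS13} A. Chiodo, D. Eisenbud, G. Farkas and F.-O. Schreyer, \emph{Syzygies of torsion bundles and the geometry of the level $\ell$ modular variety over $\overline{\mathcal M}_g$}, Invent. Math. 194 (2013), 73--118.

\bibitem[Del71]{Del71} P. Deligne, \emph{Th\'eorie de Hodge II}, Publ. Math. IH\'ES 40 (1971), 5--57.

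\bibitem[EFF85]{EFF85} P. Erd\H{o}s, P. Frankl and Z. F\"uredi, \emph{Families of finite sets in which no set is covered by the union of $r$ others}, Israel J. Math. 51 (1985), 79--89.

\bibitem[Far09]{Far09} G. Farkas, \emph{Koszul divisors on moduli spaces of curves}, Amer. J. Math. 131 (2009), 819--867.

\bibitem[Far17]{Far17} G. Farkas, \emph{Progress on syzygies of algebraic curves}, arXiv:1703.08056.

\bibitem[FK16]{FK16} G. Farkas and M. Kemeny, \emph{The generic Green--Lazarsfeld secant conjecture}, Invent. Math. 203 (2016), 265--301.

\bibitem[Gre84a]{Gre84} M. Green, \emph{Koszul cohomology and the geometry of projective varieties}, J. Differential Geom. 19 (1984), 125--171.

\bibitem[Gre84b]{Gre84b} M. Green, \emph{Koszul cohomology and the geometry of projective varieties II}, J. Differential Geom. 20 (1984), 279--289.

\bibitem[GL86]{GL86} M. Green and R. Lazarsfeld, \emph{On the projective normality of complete linear series on an algebraic curve}, Invent. Math. 83 (1986), 73--90.

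\bibitem[Har10]{Har10} R. Hartshorne, \emph{Deformation theory}, Graduate Texts in Math. 257, Springer, 2010.

\bibitem[JP16]{JP16} D. Jensen and S. Payne, \emph{Tropical independence II: the maximal rank conjecture for quadrics}, Algebra Number Theory 10 (2016), 1601--1640.

\bibitem[KS64]{KS64} W. Kautz and R. Singleton, \emph{Nonrandom binary superimposed codes}, IEEE Trans. Inform. Theory 10 (1964), 363--377.

\bibitem[Lar17]{Lar17} E. Larson, \emph{The maximal rank conjecture}, arXiv:1711.04906.

\bibitem[Laz89]{Laz89} R. Lazarsfeld, \emph{A sampling of vector bundle techniques in the study of linear series}, in Lectures on Riemann surfaces (Trieste, 1987), World Scientific, 1989, 500--559.

\bibitem[LLP26]{LLP26} J. Lee, L. Li and J. Park, \emph{Graded Betti numbers of general curves of large degree}, arXiv:2609.11161.

\bibitem[Mum70]{Mum70} D. Mumford, \emph{Abelian varieties}, Oxford University Press, 1970.

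\bibitem[PW26]{PW26} S. Payne and T. Willwacher, \emph{The Prym--Green conjecture in even genera up to 30}, arXiv:2610.05646.

\bibitem[Tru26]{Tru26} H. L. Truong, \emph{On the Prym--Green conjecture in genus 16}, arXiv:2612.22283.

\end{thebibliography}

\end{document}
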